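# The minimal pseudo-Anosov translation length on the curve graph in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $g$, we determine the least asymptotic translation length of a pseudo-Anosov map on the curve graph of the closed surface of genus $g$. It is $1/g^2$ for odd $g$ and $1/(g^2-1)$ for even $g$. We also prove the lower bound $1/(\chi^2/4+O(|\chi|))$ for all nonsporadic surfaces of finite type.

## 1. Introduction

Let $S=S_{g,n}$ be the oriented surface of genus $g$ with $n$ punctures, where $3g-3+n\ge2$, and write $S_g=S_{g,0}$. A *curve* is an isotopy class of essential nonperipheral simple closed curves. Let $d$ be the distance in the curve graph, and put
$$\ell(f)=\lim_{j\to\infty}\frac{d(\gamma,f^j\gamma)}{j},\qquad L(S)=\min\{\ell(f): f\in\operatorname{Mod}(S)\text{ pseudo-Anosov}\}.$$

**Previous results.** Gadre and Tsai [GT] proved
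$$\frac1{162(2g-2)^2+6(2g-2)}<L(S_g)\le\frac4{g^2+g-4}.$$
For punctured surfaces their lower bound is $1/(18\chi^2+O(|\chi|))$. It is quoted in this form for all surfaces in [KS]. Kin and Shin [KS] improved the upper bound to
$$L(S_g)\le \frac1{g^2-2g-1}\qquad(g\ge3).$$
To my knowledge these are the best previous bounds. Finding the exact value of $L(S_g)$, and a map attaining it, is recorded as an open problem in [B].

**New results.** Put $T_g=g^2$ for odd $g$, and $T_g=g^2-1$ for even $g$.

**Theorem A.** *For every $g\ge3$ we have $L(S_g)\le 1/T_g$. There is a constant $g_0$ such that*
$$L(S_g)=\frac1{T_g}\qquad\text{for all }g\ge g_0.$$

**Theorem B.** *There is an absolute constant $C$ such that, whenever $3g-3+n\ge 2$,*
$$L(S_{g,n})\ \ge\ \frac1{\frac14\chi(S_{g,n})^2+C|\chi(S_{g,n})|}.$$

Theorem A shows that the coefficient $\frac14$ is optimal. Explicit minimizers are given in §6. We do not compute $g_0$ or $C$, and we do not claim equality in small genus.

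**Outline.** In the spirit of [MM, GT], we first bound $1/\ell(f)$ by the exponent of a transition matrix (§2). A quadratically large exponent forces the mapping torus to have a second cohomology class, once boundedly many singular orbits are removed (§§3–4). Integrality of the Thurston norm then gives Theorem B.

Near equality, the fiber is an oriented sum of copies of two pairs of pants, and this determines the form of $f$ (§5). We bound the translation lengths of these maps from above in §6 and from below in §7. The connection between Frobenius numbers and translation lengths in a fixed fibered cone appears in Strenner's work on arc complexes [S].

**Conventions.** Write $T(f)=1/\ell(f)$ and $N=|\chi(S)|$. Constants implicit in $O(\cdot)$ and $\gg$ are absolute. We use the standard theory of pseudo-Anosov maps [FLP].

A pseudo-Anosov map $f$ is affine in a singular flat metric, with derivative $\pm\operatorname{diag}(\lambda,\lambda^{-1})$, where $\lambda>1$. Let $Z$ be the set of singularities and punctures. A *saddle connection* is a straight segment meeting $Z$ exactly in its endpoints. No saddle connection is horizontal or vertical. Two saddle connections *cross* if they meet transversally at an interior point.

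The group $\langle f\rangle$ acts freely on curves and on saddle connections. All choices attached to these objects will be made equivariantly.

**Lemma 1.1.** *Every curve has a flat geodesic representative made of saddle connections. Representatives of disjoint curves do not cross. If $S$ is closed, they also do not pass through a singularity along four distinct, alternating directions.*

*Proof.* We recall the standard argument. Regard the punctures as orbifold points of order two. The orbifold universal cover is a CAT(0) plane with a proper cocompact action of a Fuchsian group. A curve gives an element of infinite order, which has an axis. An axis missing the preimage of $Z$ can be moved parallel to itself until it meets that set.

Two axes that cross in either of the stated ways meet only once, by uniqueness of geodesics. They share no endpoint at infinity, since they would then share both and be parallel. So their endpoints are linked, and the curves intersect. ∎

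We obtain lower bounds on $\ell$ from the following immediate consequence of the triangle inequality.

**Lemma 1.2.** *Let $\tau$ be a real function on curves with $\tau(f\gamma)=\tau(\gamma)+1$. If $\tau(\gamma')-\tau(\gamma)\le w$ for all distinct disjoint curves $\gamma,\gamma'$, then $T(f)\le w$.*

## 2. A Markov partition

Let $P$ be the total number of vertical prongs at $Z$. The Euler–Poincaré formula gives $P=4g-4+2|Z|$ and $n\le |Z|\le 2N$. Hence $2N\le P\le6N$.

Let $V_0$ consist of the initial segments, of one common length, of all vertical prongs. Choose the length so that their outer endpoints lie on no horizontal separatrix. Extend each horizontal prong until it first meets $V_0$, and call the union $H$. Prolong each segment of $V_0$ until it next meets $H$, and call the union $V$. From $f(V_0)\subset V_0$ we get, in turn,
$$f^{-1}(H)\subset H,\qquad f(V)\subset V. \tag{1}$$

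The set $(V\cap H)\setminus Z$ consists of $2P$ T-junctions, one at the end of each prong. There are no closed leaves, so by Gauss–Bonnet the complementary regions of $V\cup H$ are open rectangles. They have $2P$ corners at $Z$ and $4P$ corners at T-junctions. Their number is therefore
$$m=3P/2,\qquad 3N\le m\le 9N.$$

By (1) they form a Markov partition: for $j\ge1$, each component of $f^j(R)\cap R'$ has the full height of $f^j(R)$ and the full width of $R'$. The number of these components is $(A^j)_{RR'}$, where $A$ is the transition matrix.

Since $f$ is mixing, $A$ is primitive. Let $E$ be its *exponent*, the least $j$ with $A^j>0$. Let $\Gamma$ be the digraph with an edge $R\to R'$ whenever $A_{RR'}>0$.

**Lemma 2.1.** $T(f)\le E+2m$.

*Proof.* Every row sum of $A^m$ is at least $2$. Otherwise, since any vertex can be reached from any other within $m-1$ steps, all row sums of $A$ would be $1$, contradicting primitivity. So all entries of $A^j$ are at least $4$ when $j\ge w:=E+2m$.

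An oriented saddle connection $\sigma$ starts at a corner of a rectangle. Call it *wide* if its initial segment in that rectangle reaches the opposite vertical side. Otherwise this segment reaches the opposite horizontal side. The slope of $f^j\sigma$ tends to $0$ as $j\to\infty$ and to $\pm\infty$ as $j\to-\infty$. So we may define
$$t(\sigma)=\min\{j\in\mathbb Z: f^j\sigma\text{ is wide}\}.$$

Suppose $t(\sigma')-t(\sigma)>w$, and put $i=t(\sigma')-1$. Then $f^i\sigma'$ traverses some rectangle $R'$ from bottom to top. Since $i-t(\sigma)\ge w$, the segment $f^i\sigma$ traverses at least four disjoint horizontal strips of $R'$ from left to right. One of these strips touches neither the top nor the bottom of $R'$, so $f^i\sigma$ and $f^i\sigma'$ cross.

For each curve $\gamma$, choose an oriented saddle connection $\sigma_\gamma$ in a geodesic representative. Lemmas 1.1 and 1.2, applied to $\tau(\gamma)=-t(\sigma_\gamma)$, finish the proof. ∎

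**Lemma 2.2.** *Suppose $R$ and $R'$ share a boundary segment. Then for some $i\le2P$ there are walks of length $i$ in $\Gamma$ from a common vertex to $R$ and $R'$, or from $R$ and $R'$ to a common vertex.*

*Proof.* Suppose they share a vertical segment $J$. We may take one endpoint $y$ of $J$ to be a T-junction. The points $f^{-i}(y)$, $i\ge0$, are distinct and lie in $H\setminus Z$. Hence $f^{-i}(y)\notin V$ for some $i\le2P$. Nearby points of $f^{-i}(J)$ lie in an open rectangle $R''$, and $f^i(R'')$ meets both $R$ and $R'$. The horizontal case is symmetric. ∎

## 3. Digraphs with large exponent

**Proposition 3.1.** *Let $\Gamma$ be a primitive digraph with $m$ vertices and exponent $E\ge m^2/500$, where $m$ is sufficiently large. Then there are $\theta\in\mathbb R$, $\Delta>0$, a function $z$ from vertices to $\mathbb R/\mathbb Z$, and a function $c\ge0$ on edges, such that:*

1. *$z(v)-z(u)\equiv\theta+c(uv) \pmod 1$ for each edge $uv$;*
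2. *the mean of $c$ along closed walks has minimum $0$ and maximum $\Delta$;*
3. *$\Delta=O(m^{-2})$ and $E\le 1/\Delta+O(m)$.*

*Proof.* **Step 1: closed walks are long.** Suppose a closed walk of length $s\ge1$ passes through $v$. The digraph of walks of length $s$ is strongly connected and has a loop at $v$. So every vertex can be reached from $v$ in exactly $s(m-1)$ steps, and hence in any greater number of steps. This gives the classical bound (cf. [DM])
$$E\le(s+1)(m-1). \tag{2}$$
Under our hypothesis, every nontrivial closed walk therefore has length $\gg m$.

**Step 2: an approximate period.** Fix a vertex $o$ and a simple cycle through $o$, of length $s\le m$. Let $\mathcal L$ be the set of lengths at most $3m$ of closed walks at $o$, including $0$. Choose shortest walks $p_v$ from $o$ to $v$ and $q_v$ from $v$ to $o$. As a $1$-chain, any closed walk equals
$$\sum_{e=uv}(p_ueq_v-p_vq_v), \tag{3}$$
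where the sum runs over its edges. Primitivity thus gives $\gcd\mathcal L=1$.

Let $B_j\subset\mathbb Z/s$ be the set of sums of $j$ elements of $\mathcal L$. These sets increase strictly until $B_h=\mathbb Z/s$. Every integer at least $3mh$ is the length of a closed walk at $o$. So $E\le3mh+2m$, and $h\gg m$.

By the pigeonhole principle, some $j\in[h/6,h/3)$ has $|B_{j+1}\setminus B_j|=O(1)$. Put $B=B_j$. Then $|B|\gg m$ and $B+B+B\ne\mathbb Z/s$.

For a character $\xi$ of $\mathbb Z/s$, put $\widehat B(\xi)=\sum_{y\in B}\xi(y)$. If $y\notin B+B+B$, then $\sum_\xi\widehat B(\xi)^3\overline{\xi(y)}=0$. By Parseval's identity, some nontrivial $\xi$ satisfies
$$|\widehat B(\xi)|\ge |B|^2/s\gg m.$$
For $l\in\mathcal L$ we have $B+l\subset B_{j+1}$, so
$$|\xi(l)-1|\,|\widehat B(\xi)|\le|(B+l)\triangle B|=O(1).$$
Write $\xi(l)=e^{2\pi i\vartheta l}$, where $s\vartheta\in\mathbb Z$ and $\vartheta\notin\mathbb Z$. We have shown that $\vartheta l$ is within $O(1/m)$ of an integer for every $l\in\mathcal L$.

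**Step 3: an integral cochain.** For a closed walk $\gamma$ at $o$ of length $|\gamma|\le3m$, let $[\gamma]$ be the integer nearest to $\vartheta|\gamma|$. For large $m$, any relation $|\gamma_1|+|\gamma_2|=|\gamma_3|+|\gamma_4|$ implies $[\gamma_1]+[\gamma_2]=[\gamma_3]+[\gamma_4]$.

For an edge $e=uv$, define $\eta(e)=[p_ueq_v]-[p_vq_v]$, and extend $\eta$ additively to walks. For every walk $w$ from $o$ to $v$ of length at most $2m$,
$$\eta(w)=[wq_v]-[p_vq_v].$$
This follows by induction on length from the identity $|wq_u|+|p_ueq_v|=|weq_v|+|p_uq_u|$, where now $w$ ends at $u$.

For a simple cycle $\gamma$ at $v$ we obtain
$$\eta(\gamma)=[p_v\gamma q_v]-[p_vq_v]=\vartheta|\gamma|+O(1/m).$$
By Step 1, all means of $\eta$ along closed walks are $\vartheta+O(m^{-2})$.

These means are not all equal. Indeed, the chosen cycle of length $s$ has mean exactly $\vartheta$. If every mean were $\vartheta$, then $\vartheta\mathcal L\subset\mathbb Z$, which would force $\vartheta\in\mathbb Z$.

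The vectors $(|\gamma|,\eta(\gamma))$ of closed walks therefore generate a subgroup of $\mathbb Z^2$ with a basis $(1,r),(0,q)$, where $q\ge1$. Replace $\eta(e)$ by $(\eta(e)-r)/q$ on every edge. The vectors of closed walks now generate exactly $\mathbb Z^2$. Let $\theta$ and $\theta+\Delta$ be the least and greatest means of the new $\eta$. They are attained on simple cycles $\gamma_-$ and $\gamma_+$, and $0<\Delta=O(m^{-2})$.

Let $\pi(v)$ be the minimum of $\eta(w)-\theta|w|$ over walks $w$ from $o$ to $v$. It exists because this quantity is nonnegative on closed walks. Then
$$c(uv)=\eta(uv)-\theta+\pi(u)-\pi(v)\ge0,\qquad z(v)=\eta(p_v)-\pi(v)\bmod1$$
satisfy assertions 1 and 2.

**Step 4: the exponent.** The vectors of $\gamma_-$ and $\gamma_+$ generate a subgroup of $\mathbb Z^2$ of index $I=|\gamma_-||\gamma_+|\Delta=O(1)$. By (3), every coset contains the vector of a closed walk at $o$ of length at most $K=2mI$. Such a vector has the form
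$$r_-(1,\theta)+r_+(1,\theta+\Delta),\qquad 0\le r_\pm\le K.$$

Let $l\ge2K+1/\Delta$ be an integer. Choose a real number $s_+\in[K,l-K]$ with $l\theta+s_+\Delta\in\mathbb Z$, and put $s_-=l-s_+$. Since $s_\pm\ge K$, the lattice point $s_-(1,\theta)+s_+(1,\theta+\Delta)$ equals its coset representative plus a nonnegative integer combination of the vectors of $\gamma_\pm$.

Any two vertices are joined by a walk of length at most $4m$ that visits $o$, $\gamma_-$ and $\gamma_+$. Inserting the closed walks just found increases its length by exactly $l$. Hence $E\le4m+2K+1/\Delta+1$. ∎

## 4. The Thurston norm and Theorem B

Throughout this section, assume that $N$ is large and
$$T(f)\ge N^2/5. \tag{4}$$
By Lemma 2.1 and $m\le9N$, Proposition 3.1 applies to $\Gamma$. It gives $z,c,\theta,\Delta$ with
$$T(f)\le1/\Delta+O(N),\qquad \Delta=O(N^{-2}). \tag{5}$$
Any walk can be closed up using at most $m$ more edges. So the sum of $c$ along a walk of length $l$ lies in $[0,(l+m)\Delta]$.

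To *blow up* a point of $Z$ is to replace it by its circle of directions. The map $f$ extends to the blow-up of any invariant subset of $Z$.

**Lemma 4.1.** *There is an $f$-invariant set $Y\subset Z$ with $|Y|=O(1)$ and the following property. On the compact surface $\Sigma$ obtained by blowing up $Y$ and the punctures, there are continuous maps $\zeta:\Sigma\to\mathbb R/\mathbb Z$ and $\delta:\Sigma\to\mathbb R$ such that:*

1. *$\zeta$ is not null-homotopic, and it has nonzero degree on each circle coming from $Y$;*
2. *$\zeta\circ f-\zeta\equiv\delta \pmod 1$;*
3. *the sums $\sum_{i=0}^{l-1}\delta(f^iy)$ lie within a distance of $[l\theta,l(\theta+\Delta)]$ that is bounded independently of $l$ and $y$.*

*Proof.* First blow up all of $Z$, obtaining $\Sigma_0$. Two distinct rectangles whose closures meet in $\Sigma_0$ share a boundary segment. By Lemma 2.2, their $z$-values are within
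$$\varepsilon=(2P+m)\Delta=O(1/N)$$
of each other. Take a partition of unity subordinate to small neighborhoods of the closed rectangles, and use it to average the values $z(R)$ inside short arcs of the circle. This gives a continuous map $\zeta_0:\Sigma_0\to\mathbb R/\mathbb Z$. For $y$ in an open rectangle $R$, we can write $\zeta_0(y)=z(R)+r(y)$ with $|r(y)|\le\varepsilon$.

The map $\zeta_0\circ f-\zeta_0$ is everywhere within $3\varepsilon$ of $\theta$. Its real lift $\delta_0$ nearest to $\theta$ is continuous, and
$$\delta_0(y)=\theta+c(RR')+r(fy)-r(y)\qquad\text{for }y\in R\cap f^{-1}R'. \tag{6}$$
Summing (6) proves assertion 3 for $\delta_0$ on a dense set, and hence everywhere.

Suppose $\zeta_0$ had a real lift $\tilde\zeta$. Then $\delta_0-(\tilde\zeta\circ f-\tilde\zeta)$ would be constant, and $\tilde\zeta-r$ would be constant on each rectangle. By (6), $c$ would have the same mean along all closed walks. This contradicts $\Delta>0$.

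Let $Y$ be the set of points of $Z$ on whose circles $\zeta_0$ has nonzero degree. It is invariant, because $\zeta_0\circ f$ is homotopic to $\zeta_0$. The circle of a $j$-pronged point consists of $2j$ arcs, and $\zeta_0$ varies by at most $2\varepsilon$ on each. So points of $Y$ have at least $1/(4\varepsilon)$ prongs, and $|Y|\le4\varepsilon P=O(1)$.

We obtain $\Sigma$ from $\Sigma_0$ by collapsing an invariant family of circles of degree zero. Choose a continuous real function $\beta$ such that $\zeta=\zeta_0+\beta$ vanishes on these circles. Then $\delta=\delta_0+\beta\circ f-\beta$ is integer-valued, hence constant, on each of them. Both maps descend to $\Sigma$ and have the required properties. ∎

Let $M=\Sigma\times[0,1]/\big((y,1)\sim(fy,0)\big)$. Its interior is hyperbolic of finite volume [T2]. Let $x$ be the Thurston norm on $H^1(M;\mathbb R)$. We use the following results from [T1].

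* The function $x$ is a norm, and it is the maximum of finitely many integral linear functionals. A nonzero integral class $\alpha$ is dual to an incompressible surface $F$, with essential boundary curves and all components of negative Euler characteristic, such that $x(\alpha)=-\chi(F)$.
* The classes of closed $1$-forms that are nonsingular on $M$ and on $\partial M$ form a union of open cones over top-dimensional faces of the unit ball.
* A fiber is norm-minimizing, and every connected norm-minimizing surface in its class is isotopic to it.

**Lemma 4.2.** *The function $x\bmod2$ is additive on $H^1(M;\mathbb Z)$.*

*Proof.* For $F$ as above, $x(\alpha)$ has the parity of the number of boundary curves of $F$. If $\alpha$ restricts to $(i,j)$ on a boundary torus, the number of curves on that torus is congruent to $\gcd(i,j)\equiv i+j+ij \pmod 2$. Therefore
$$x(\alpha+\alpha')-x(\alpha)-x(\alpha')\equiv\langle\alpha\cup\alpha',[\partial M]\rangle=0\pmod2.\qquad∎$$

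Let $\phi$ be the class of the fibration, so that $x(\phi)=|\chi(\Sigma)|=N+O(1)$. Let $\psi$ be the class of the circle-valued map $(y,s)\mapsto\zeta(y)+s\delta(y)$. Since $\psi$ is nonzero on $\Sigma$, the lattice $\Lambda=\mathbb Z\phi+\mathbb Z\psi$ has rank two.

**Lemma 4.3.** *There are independent classes $\omega_1,\omega_2\in\Lambda$, with norms $x_1,x_2$, and positive integers $a,b,D$ with $\gcd(a,b)\mid D$, such that*
$$D\phi=b\omega_1+a\omega_2,\qquad Dx(\phi)=bx_1+ax_2,\qquad \Delta\ge\frac D{ab},\qquad x_1,x_2\ge D.$$

*Proof.* Let $e\le x$ be the integral functional defining the fibered face of $\phi$. Put $K=\{x=e\}\cap(\Lambda\otimes\mathbb R)$. This is a rational cone that contains no line and has $\phi$ in its interior. Write the primitive vectors of $\Lambda$ on its boundary rays as
$$\omega_1=a\psi-i_1\phi,\qquad \omega_2=i_2\phi-b\psi,\qquad a,b\ge1.$$
With $D=ai_2-bi_1\ge1$, the two equalities and the divisibility follow.

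We next show that $\psi-r\phi\in K$ for $r<\theta$, by the usual averaging argument for cross sections (cf. [F]). Replacing $\zeta$ by $\zeta+\beta$ and $\delta$ by $\delta+\beta\circ f-\beta$ does not change $\psi$. In this way we may replace $\delta$ by $\frac1l\sum_{i<l}\delta\circ f^i$. For large $l$, Lemma 4.1 then gives $\delta>r'$ everywhere, for some $r'>r$. This inequality survives a small approximation making $f$ and $\zeta$ smooth.

Let $\kappa:[0,1]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ near $1$. The map
$$G(y,s)=\zeta(y)+r's+\kappa(s)(\delta(y)-r')$$
represents $\psi$, and $dG-r\,ds$ is positive on $\partial_s$. So are its convex combinations with $ds$. Hence $\psi-r\phi$ lies in the same fibered cone as $\phi$.

Likewise $r\phi-\psi\in K$ for $r>\theta+\Delta$. It follows that
$$\theta\le i_1/a<i_2/b\le\theta+\Delta,$$
and so $\Delta\ge D/(ab)$.

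Finally, consider the function $x-e$. It is subadditive, it vanishes on $K$, and it is positive on $\Lambda\setminus K$. Since $K\cap\Lambda$ generates $\Lambda$, Lemma 4.2 shows that it takes even values on $\Lambda$. Extending $\omega_1$ to a basis of $\Lambda$, we find $\nu\in\Lambda$ and $j\ge0$ with $D\nu=j\omega_1-\omega_2$. Then $\nu\notin K$, so
$$2D\le(x-e)(D\nu)\le(x-e)(j\omega_1)+(x-e)(-\omega_2)=2x_2.$$
By symmetry, $x_1\ge D$ as well. ∎

**Proof of Theorem B.** Lemma 4.3 and the arithmetic–geometric mean inequality give
$$\frac1\Delta\le\frac{ab}D\le\frac{D\,x(\phi)^2}{4x_1x_2}\le\frac{x(\phi)^2}{4\max(x_1,x_2)}.$$
Combined with (5), this yields
$$T(f)\le\frac{N^2}{4\max(x_1,x_2)}+O(N). \tag{7}$$
This proves the theorem when $N$ is large and (4) holds. If (4) fails, there is nothing to prove. If $N$ is bounded, Lemma 2.1 and (2), with $s\le m$, bound $T(f)$. ∎

Comparing (4) and (7) gives more. For large $N$, they force $x_1=x_2=1$, and hence $D=1$. Also $ab\ge1/\Delta\gg N^2$. Thus
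$$x_1=x_2=1,\quad \phi=b\omega_1+a\omega_2,\quad x(\phi)=a+b,\quad\gcd(a,b)=1,\quad a,b\ge5. \tag{8}$$

## 5. Necklace maps

From now on $S$ is closed.

**Definition.** Let $3\le a<b$ be coprime, and put $p=a+b$. Let $f$ be an orientation-preserving homeomorphism of $S$ that preserves a finite set $Y$. We call $f$ a *necklace map of type $(a,b)$* if there is a pair $\mu_0$ of arcs with endpoints in $Y$ whose images $\mu_t=f^t(\mu_0)$ satisfy the following conditions, up to isotopy relative to $Y$.

* The $2p$ arcs in $\mu_0,\dots,\mu_{p-1}$ are the edges of a cell decomposition $\mathcal Q_0$ of $S$ with vertex set $Y$.
* The faces are quadrilaterals $Q(s,s')$, one for each pair $0\le s<s'<p$ with $s'-s\in\{a,b\}$. The two arcs of $\mu_s$ form one pair of opposite sides of $Q(s,s')$, and the two arcs of $\mu_{s'}$ form the other.

The $p$ quadrilaterals form a single cycle, along which the arc indices advance by $a$ modulo $p$.

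**Proposition 5.1.** *For large $g$, let $f$ be a pseudo-Anosov map of $S_g$ with $T(f)\ge(2g-2)^2/5$. Then $f$ or $f^{-1}$ is a necklace map with $a\ge5$, relative to a set $Y$ of its singularities.*

*Proof.* We use the notation of §4 and the relations (8). By symmetry, assume $a<b$.

**Two pairs of pants.** Represent $\omega_i$ by a connected incompressible surface $F_i$ with $\chi(F_i)=-1$. Such a surface has boundary, so $\partial M\neq\emptyset$.

Every boundary circle of $\Sigma$ comes from $Y$. Hence $\phi$ and $\psi$ are independent on each boundary torus $U$ of $M$, and the numbers
$$I_U=\langle\omega_1\cup\omega_2,[U]\rangle$$
are nonzero. Their sum is zero, so there are at least two boundary tori.

Each $F_i$ meets every boundary torus, and is therefore a pair of pants. It has one or two boundary curves on each torus. These curves are coherently oriented, since their total class on that torus is nonzero.

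Adams [Ad] proved that an embedded incompressible thrice-punctured sphere in an orientable finite-volume hyperbolic $3$-manifold is isotopic to a totally geodesic one. Make $F_1$ and $F_2$ totally geodesic, and truncate the cusps along small horospherical tori. We determine their intersection $W$; compare [Ag].

The intersection is transverse and consists of simple geodesics. A thrice-punctured sphere has no simple closed geodesic, so $W$ consists of arcs. The boundary curves of the $F_i$ are Euclidean geodesics. So all their intersections on $U$ have the sign of $I_U$, and every boundary curve of either surface meets $W$.

Give each boundary curve the sign of its torus. The two ends of an arc of $W$ have opposite signs. Two distinct cusps of a thrice-punctured sphere are joined by exactly one simple geodesic. It follows that $W$ consists of exactly two arcs, which in each $F_i$ join one boundary curve to the other two.

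Cutting $F_i$ along $W$ therefore gives an octagon $F_i'$. Four of its sides lie in $\partial M$. The other four alternate between the positive and negative sides of the other surface, because the intersection signs along each boundary curve agree.

**The fiber.** Take product neighborhoods $F_i\times[0,1]$ that meet in $W\times[0,1]^2$. Let $y_i:M\to\mathbb R/\mathbb Z$ be the normal coordinate on the $i$th neighborhood, extended by $0$. Then $by_1+ay_2$ represents $\phi$.

Its level set $\Sigma'$ at $1/2$ consists of $b$ copies of $F_1'$, $a$ copies of $F_2'$, and the $p$ pairs of bands
$$W\times\{(y_1,y_2)\in[0,1]^2:by_1+ay_2=p-\tfrac12-s\},\qquad 0\le s<p.$$
The copies of $F_1'$ join pair $s$ to pair $s+a$, and the copies of $F_2'$ join pair $s$ to pair $s+b$. So $\Sigma'$ is connected and $\chi(\Sigma')=-p=-x(\phi)$. Hence $\Sigma'$ is isotopic to $\Sigma$.

In the infinite cyclic cover $\Sigma\times\mathbb R$, lift $by_1+ay_2$ to a real function $\tilde y$. Let $W_t\times[0,1]^2$ be the lift of $W\times[0,1]^2$ on which $\tilde y=t+by_1+ay_2$. Projecting $W_t$ to $\Sigma$ gives a pair $\mu_t$ of proper homotopy classes of arcs. The deck group shifts the $W_t$, so after possibly inverting $f$ we have $f(\mu_t)=\mu_{t+1}$.

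The level set $\tilde y=p-\frac12$ is a lift of $\Sigma'$, and its $s$th pair of bands is parallel to $W_s$. Its projection to $\Sigma$ is properly homotopic to a homeomorphism. Collapsing the boundary circles to points gives the required cell decomposition. ∎

### The geometry of a necklace map

Let $f$ be any necklace map, and put $\mathcal Q_t=f^t\mathcal Q_0$. This decomposition has edges $\mu_t,\dots,\mu_{t+p-1}$, and we denote its faces by $Q(s,s')$ as before.

Call a corner of $Q(s,s')$, where $s<s'$, *obtuse* if turning counterclockwise through it leads from $\mu_s$ to $\mu_{s'}$. Otherwise call it *acute*. The *short diagonal* joins the two obtuse corners. Write
$$u_t=\text{short diagonal of }Q(t,t+b),\qquad v_t=\text{short diagonal of }Q(t,t+a).$$

The decompositions $\mathcal Q_t$ and $\mathcal Q_{t+1}$ differ only in the annulus
$$C_t=Q(t,t+a)\cup Q(t,t+b)=Q(t+a,t+p)\cup Q(t+b,t+p).$$
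Lift $C_t$ to a strip, with top vertices $A_i$ and bottom vertices $B_i$ numbered from left to right. Choose the numbering so that the arcs $A_iB_i$ lift $\mu_t$, and so that $A_iA_{i+1}$ and $B_iB_{i+1}$ lift $\mu_{t+b}$ for even $i$ and $\mu_{t+a}$ for odd $i$.

Let $e_t(i,j)$ be the image of the arc $A_iB_{i+j}$. It depends on $i$ only modulo $2$. Opposite sides of the new quadrilaterals carry equal indices, so
$$\mu_{t+p}=\{e_t(0,2k),\,e_t(1,2k)\}$$
for some integer $k$. This *twisting number* is independent of $t$. After reversing the orientation of $S$ if necessary, we may assume $k\ge0$. From the definitions,
$$u_t=e_t(0,1),\quad v_t=e_t(1,1),\quad u_{t+a}=e_t(0,2k-1),\quad v_{t+b}=e_t(1,2k-1). \tag{9}$$

If $k=0$, then $\mu_{t+p}=\mu_t$. If $k=1$, then $u_{t+a}=u_t$. In both cases an essential arc of $S\setminus Y$ is periodic. So the maps of Proposition 5.1 have $k\ge2$.

**Lemma 5.2.** *We have $|Y|\in\{2,3,4\}$ and $p=2g-2+|Y|$. If $|Y|=4$, each closed quadrilateral is embedded. If $|Y|=3$, its only self-identification is of two opposite corners, at a vertex $y_0$ that is the same for all $Q(s,s')$.*

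*Proof.* Turning counterclockwise around a vertex, we run through the cycle of quadrilaterals a positive number of times, in a constant direction. So every vertex is a corner of every quadrilateral, with multiplicity independent of the quadrilateral. Adjacent corners of a quadrilateral correspond to opposite directions, and hence to different vertices.

These observations give the claims within each $\mathcal Q_t$. The vertex $y_0$ is the common endpoint of the two arcs of each $\mu_s$, so it does not depend on $t$. Finally, $2-2g=|Y|-2p+p$. ∎

**Lemma 5.3.** *Suppose $k\ge2$. Let $\lambda>1$ satisfy $\lambda^p+1=k(\lambda^a+\lambda^b)$, and put $h_t=(\lambda^t,\lambda^{-t})$. Then $f$ is isotopic to a pseudo-Anosov map of $S$ with singular set $Y$. In its flat metric, every $Q(s,s')$ is a parallelogram spanned by $h_s$ and $h_{s'}$. For $1\le j\le2k-1$, the arc $e_t(i,j)$ is a straight segment of negative slope.*

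*Proof.* Such a $\lambda$ exists by the intermediate value theorem. The equation is invariant under $\lambda\mapsto\lambda^{-1}$, so
$$h_t+h_{t+p}=k(h_{t+a}+h_{t+b}). \tag{10}$$
Realize the faces of $\mathcal Q_t$ as the stated parallelograms, respecting orientation. They glue by translations and half-turns. The strip covering $C_t$ develops with $A_{i+1}-A_i$ alternately equal to $h_{t+b}$ and $h_{t+a}$, and with $B_i=A_i-h_t$.

By (10), $B_{i+2k}-A_i=h_{t+p}$. This vector has smaller slope than $h_{t+a}$ and $h_{t+b}$. So the parallelograms it spans with the top edges tile the same strip. Thus $\mathcal Q_t$ and $\mathcal Q_{t+1}$ define the same flat structure. Since $f$ carries the first to the second, it is isotopic to an affine map with derivative $\pm\operatorname{diag}(\lambda,\lambda^{-1})$.

One circuit of the cycle of quadrilaterals around a vertex passes through either $a$ or $b$ obtuse corners. Each obtuse corner contains exactly one quadrant of negative slope. So every vertex has cone angle at least $a\pi\ge3\pi$, and the affine map is pseudo-Anosov on $S$.

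Both coordinates of $B_{i+j}-A_i$ increase with $j$. The first is positive at $j=1$, and the second is negative at $j=2k-1$. These segments therefore have negative slope. They lie in the strip because its two boundaries are increasing graphs. ∎

## 6. The upper bound

Write $\mathbb N=\{0,1,2,\dots\}$ and $\langle a,b\rangle=\mathbb Na+\mathbb Nb$. We use Sylvester's classical symmetry: for coprime $a,b$ and any integer $j$,
$$j\notin\langle a,b\rangle\iff ab-a-b-j\in\langle a,b\rangle. \tag{11}$$

Let $3\le a<b$ be coprime with $p=a+b=2g+2$. Draw $p$ equally spaced meridians on the sphere, and label them by $\mathbb Z/p$ so that labels advance by $a$ from one meridian to the next. Place a branch point on the equator midway between each two consecutive meridians. The double branched cover is $S_g$.

Let $\alpha_s$ be the lift of the equatorial arc that crosses meridian $s$ and joins the two neighboring branch points. Among these curves, $\alpha_s$ meets only $\alpha_{s\pm a}$. Let $D_s$ be the Dehn twist about $\alpha_s$, and let $\rho$ be a lift of the rotation that adds $1$ to the labels. For $k\ge2$, put
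$$f=D_0^k\rho.$$

Let $\mu_0$ be the lift of meridian $0$. Then $f^s(\mu_0)$ is the lift of meridian $s$ for $0\le s<p$, and $f^p(\mu_0)=D_0^k(\mu_0)$. So $f$ is a necklace map with twisting number $\pm k$, and it is pseudo-Anosov by Lemma 5.3.

Lifting braids of this kind is also the method of [KS]; see [KT] for such braids. For $k=2$ and the pairs $(a,b)$ chosen below, the stretch factors are those of Venzke's braids. Tsang and Zeng [TZ] showed that these are minimal among hyperelliptic maps in large genus.

**Proposition 6.1.** *Put $l=a(b-2)$. The curves $\alpha_a$ and $f^l(\alpha_a)$ are disjoint. Hence $T(f)\ge a(b-2)$.*

*Proof.* We have
$$f^l(\alpha_a)=D_0^kD_1^k\cdots D_{l-1}^k(\alpha_{l+a}).$$
Start with the collection $\{\alpha_{l+a}\}$. For $t=l-1,\dots,0$ in turn, add $\alpha_t$ if it meets a curve already in the collection. Then $f^l(\alpha_a)$ lies in a regular neighborhood of the final collection.

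Suppose it meets $\alpha_a$ essentially. Then there are integers $0\le t_1<\dots<t_r<l$, with $r\ge0$, such that consecutive terms of
$$a,\ t_1,\ \dots,\ t_r,\ l+a$$
differ by $\pm a$ modulo $p$. We show that $l-(b-a)\in\langle a,b\rangle$. This contradicts (11), since $l-(b-a)=ab-a-b$.

Suppose $r\ge1$. Then $t_1\in\{0,2a\}+p\mathbb N$, and each $t_{i+1}-t_i\in\{a,b\}+p\mathbb N$. So $t_r\in\langle a,b\rangle$. Also $l-t_r\in\{b-a,p\}+p\mathbb N$. Therefore
$$l-(b-a)\in t_r+\{0,2a\}+p\mathbb N\subset\langle a,b\rangle.$$

Suppose $r=0$. Then $l\equiv\pm a\pmod p$ and $l>a$, so $l\in\{b,a+p\}+p\mathbb N$. Hence $l-(b-a)\in\{a,3a\}+p\mathbb N\subset\langle a,b\rangle$. ∎

Take $(a,b)=(g,g+2)$ for odd $g\ge3$, and $(a,b)=(g-1,g+3)$ for even $g\ge4$. These pairs are coprime, and $a(b-2)=T_g$. This proves the upper bound in Theorem A.

## 7. The lower bound for necklace maps

In this section $f$ is a necklace map with $k\ge2$ and $5\le a<b$, and $S$ carries the flat metric of Lemma 5.3.

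A *rectangle* now means an isometrically immersed rectangle with horizontal and vertical sides and no singularity in its interior. A *veering edge* is a saddle connection $e$ that is the diagonal of a rectangle, denoted $R(e)$. These are the edges of Agol's veering triangulation in Guéritaud's description; see [MT]. The only singularities in the closed rectangle $R(e)$ are the endpoints of $e$.

### 7.1. The veering edges

**Lemma 7.1.** *The veering edges are exactly the arcs $e_t(i,j)$ with $0\le j\le2k$.*

*Proof.* We first place each end of a listed arc in a bi-infinite *fan* of listed arcs within its quadrant. Consecutive members of a fan bound a triangle whose third side is a listed arc with slope of the opposite sign.

At each end of an arc of $\mu_t$, one of $Q(t,t+a)$ and $Q(t,t+b)$ has an acute corner. So does one of $Q(t-a,t)$ and $Q(t-b,t)$. Iterating gives a fan whose third sides are short diagonals.

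At a vertex of the strip covering $C_t$, the arcs with $1\le j\le2k-1$ ending there form a finite fan, with third sides on the boundary of the strip. By (9), it runs from $u_t$ to $u_{t+a}$ or from $v_t$ to $v_{t+b}$. Both ends of each of these short diagonals occur, so the finite fans concatenate to bi-infinite ones.

Every quadrant contains an end of an edge or of a short diagonal of $\mathcal Q_0$, so every quadrant contains a fan. The slopes along a fan tend to $0$ in one direction and to $\pm\infty$ in the other.

Develop a fan into the plane and reflect it into the first quadrant. Its far endpoints $(x_i,y_i)$ have $x_i$ increasing and $y_i$ decreasing. Its triangles fill the region between the axes and the polygonal line through these points. So every listed arc is a veering edge.

Now consider a saddle connection leaving strictly between members $i$ and $i+1$. It enters the rectangle $[x_i,x_{i+1}]\times[y_{i+1},y_i]$ of the third side, and it cannot end in that closed rectangle. Its endpoint $(x,y)$ therefore satisfies $x>x_i$ and $y>y_{i+1}$, and also $x>x_{i+1}$ or $y>y_i$. A rectangle with this diagonal would contain $(x_{i+1},y_{i+1})$ or $(x_i,y_i)$ in its interior. So this saddle connection is not a veering edge. ∎

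### 7.2. Which veering edges cross

In the universal cover, write $e\preceq e'$ if $R(e)\cap R(e')$ has the full width of $R(e)$ and the full height of $R(e')$. This relation is transitive. We record three elementary properties.

* Edges leaving a common endpoint into the same quadrant are comparable. So are crossing edges, because $e'$ cannot cut off a singular corner of $R(e)$ and must therefore join opposite sides. In both cases the wider edge is the larger.
* Distinct comparable edges either cross or share an endpoint. They cannot do both, by uniqueness of geodesics.
* If $e\preceq e'\preceq e''$, then $R(e)\cap R(e'')\subset R(e')$. So a common endpoint of $e$ and $e''$ is also an endpoint of $e'$.

For edges in $S$, write $e\preceq e'$ if this holds for some lifts, and $e\prec e'$ if it holds for some crossing lifts. By the properties above, a chain of relations $\preceq$ containing at least one $\prec$ gives $\prec$ between its ends.

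The following relations hold for all $t$.

**(R1)** Each arc of $\mu_t$ is $\preceq$ some arc of $\mu_{t+a}$, and each arc of $\mu_{t+a}$ is $\succeq$ some arc of $\mu_t$. The same holds with $b$ in place of $a$.

This is seen at the acute corners of the parallelograms.

**(R2)** We have $e_t(i,j)\preceq e_t(i',j')$ for all $i,i'$ and $1\le j<j'\le2k-1$. In particular, $u_t\preceq u_{t+a}$ and $v_t\preceq v_{t+b}$.

Indeed, the second arc is wider, and the lifts with $i'\in\{i,i-1\}$ cross or share an end in the same quadrant.

**(R3)** Let $e$ be $u_t$, $v_t$ or an arc of $\mu_t$. Let $e'$ be $u_{t+a}$, $v_{t+b}$ or an arc of $\mu_{t+p}$. Then $e\prec e'$, except possibly for the pairs $(u_t,u_{t+a})$ and $(v_t,v_{t+b})$.

Indeed, $e_t(i,j)$ and $e_t(i',j')$ cross in the annulus if $j'-j\ge3$, or if $j'-j=2$ and $i\not\equiv i'\pmod2$. The second arc is then wider. Now apply (9) and $k\ge2$.

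**(R4)** We have $u_t\prec u_{t+2a}$ and $v_t\prec v_{t+2b}$.

To see this, choose lifts $\tilde u_t\preceq\tilde u_{t+a}\preceq\tilde u_{t+2a}$ using the fans at opposite ends of the middle edge. A common endpoint of the outer two edges would be an endpoint of the middle one. We would then have two distinct geodesics with the same endpoints. So the outer edges cross. The argument for $v_t$ is identical.

Assign to each veering edge a set of integers:
$$X(e)=\begin{cases}\{t\}&e\in\mu_t,\\ \{t,t+b\}&e=u_t,\\ \{t,t+a\}&e=v_t,\\ \{t+a,t+b\}&e=e_t(i,j),\ 2\le j\le2k-2.\end{cases}$$
Should an edge have several descriptions, fix one.

**Lemma 7.2.** *Let $x\in X(e)$ and $x'\in X(e')$. If $x'-x-p\in\langle a,b\rangle\setminus\{0\}$, then $e$ and $e'$ cross.*

*Proof.* We prove $e\prec e'$. By (R2), an edge $q=e_t(i,j)$ of the fourth kind satisfies
$$u_t,v_t\preceq q\preceq u_{t+a},v_{t+b}.$$
Each element of $X(q)$ belongs to $X(u_t)\cup X(v_t)$, and also to $X(u_{t+a})\cup X(v_{t+b})$. So it suffices to treat edges of the first three kinds.

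We may take $x=\min X(e)$ and $x'=\max X(e')$, since this preserves the hypothesis. Write
$$t=x'-p=x+ia+jb,\qquad i,j\ge0,\quad(i,j)\ne(0,0).$$
Then $e$ is $u_x$, $v_x$ or an arc of $\mu_x$, while $e'$ is $u_{t+a}$, $v_{t+b}$ or an arc of $\mu_{t+p}$.

If $e\in\mu_x$, use (R1) to reach an arc of $\mu_t$, and then apply (R3). If $e'\in\mu_{t+p}$, apply (R3) to $e$ and both arcs of $\mu_{x+p}$, and then use (R1).

Otherwise, by symmetry, we may assume $e=u_x$. Then
$$u_x\preceq u_{x+ia}\prec v_{x+ia+b}\preceq v_{t+b},$$
which handles $e'=v_{t+b}$. For $e'=u_{t+a}$ and $j\ge1$, use
$$u_x\prec v_{x+ia+b}\preceq v_t\prec u_{t+a}.$$
For $e'=u_{t+a}$ and $j=0$, we have $i\ge1$, so $u_x\prec u_{x+2a}\preceq u_{t+a}$. ∎

### 7.3. Replacing curves by veering edges

The next lemma is a version of the rectangle hull construction of Minsky and Taylor [MT]. Its proof follows theirs.

**Lemma 7.3.** *To each saddle connection one can assign a path of veering edges, homotopic to it relative to its endpoints, with the following property. If two saddle connections, possibly equal, do not cross, then no edges of their paths cross.*

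*Proof.* Orient the saddle connection $\sigma$ and lift it to the universal cover. Say it points up and to the right. We consider rectangles whose diagonals are subsegments of $\sigma$.

Start with a small such rectangle at the initial point $q_0$. Advance the front end of its diagonal until a singularity appears on the top or right side, and call the resulting rectangle $R_0$. If the front end is the terminal point of $\sigma$, call it $q_1$ and stop. Otherwise, advance the rear end until the last singularity on these two sides becomes a corner, and call that singularity $q_1$. The front end can now advance again, and we repeat.

Only finitely many singularities lie within a bounded distance of $\sigma$, so the process ends. It gives distinct rectangles $R_i$ containing $q_i$ and $q_{i+1}$. The segments $q_iq_{i+1}$ are veering edges, and they form the required path.

Suppose two such edges $e\subset R$ and $e'\subset R'$ cross, with $e\preceq e'$. Develop their rectangles as $R(e)=I\times J$ and $R(e')=I'\times J'$. Then $I\subset\operatorname{int}I'$ and $J'\subset\operatorname{int}J$.

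The endpoints of $e'$ are not interior to $R$. So the horizontal range of $R$ lies in $I'$, and hence in the horizontal range of $R'$. Similarly, the vertical range of $R'$ lies in $J$, and hence in the vertical range of $R$. The diagonals of $R$ and $R'$ therefore meet.

If they met at a singularity, it would be a common corner lying in $\partial I'\times\partial J$. It would then be joined vertically to an endpoint of $e'$, which is impossible. So the two lifted saddle connections cross or coincide. If they coincide, equality of slopes forces $R=R'$, and then $e=e'$, a contradiction. Hence they cross. ∎

For a curve $\gamma$, replace each saddle connection in a geodesic representative by its path. Let $X(\gamma)$ be the union of the sets $X(e)$ over the edges of the resulting closed path. Put
$$\Omega=\langle a,b\rangle\cup\{ab-a-b\}.$$
By Lemmas 1.1, 7.2 and 7.3, together with (11), disjoint curves $\gamma,\gamma'$ satisfy
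$$ab-(x'-x)\in\Omega\qquad\text{for all }x\in X(\gamma),\ x'\in X(\gamma'). \tag{12}$$

Choose $x_1\le x_2$ in $X(\gamma)$ as follows. If possible, arrange $x_2-x_1\notin\{0,a,b\}$. Failing that, arrange $x_2>x_1$ if possible. Define
$$w(\gamma)=x_2-x_1,\qquad\tau(\gamma)=\tfrac12(x_1+x_2).$$
With equivariant choices, $\tau(f\gamma)=\tau(\gamma)+1$.

**Lemma 7.4.** *If $|Y|=4$, then $w(\gamma)\notin\{0,a,b\}$ for every curve $\gamma$. If $|Y|=3$, then $w(\gamma)>0$ for every curve, and two distinct disjoint curves cannot both have $w\in\{a,b\}$.*

*Proof.* If $w(\gamma)=0$, then $\gamma$ is homotopic into a single $\mu_t$. For $|Y|\ge3$, this graph is a forest by Lemma 5.2, which is impossible.

Suppose $w(\gamma)\in\{a,b\}$. Since $b\ne2a$, any three distinct integers include two whose difference is not $\pm a$ or $\pm b$. So $X(\gamma)=\{s,s'\}$ with $s'-s\in\{a,b\}$. Every edge in the path for $\gamma$ is then a side or the short diagonal of $Q(s,s')$. For $|Y|=4$, this quadrilateral is an embedded disk, which is again impossible.

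For $|Y|=3$, the closed quadrilateral retracts onto its diagonal loop at $y_0$. Since $\gamma$ is simple and essential, it is homotopic to this loop.

The half-turns of the parallelograms in any $\mathcal Q_t$ fit together to an isometric involution of $S$. Choose $\mathcal Q_t$ containing $Q(s,s')$. The involution fixes $y_0$ and exchanges the two ends of the loop. So the loop bisects the cone angle at $y_0$, and in particular it is geodesic. Two distinct such loops have alternating directions at $y_0$. By Lemma 1.1, the corresponding curves intersect. ∎

### 7.4. The exact bound

**Proposition 7.5.** $T(f)\le T_g$.

*Proof.* Let $\gamma,\gamma'$ be distinct disjoint curves, and put $w=w(\gamma)$ and $w'=w(\gamma')$. Applying (12) to the chosen pairs gives an integer $y$ with
$$y,\quad y+w,\quad y+w',\quad y+w+w'\ \in\Omega,$$
and
$$\tau(\gamma')-\tau(\gamma)=ab-\bar y,\qquad\text{where }\bar y=y+\tfrac12(w+w').$$
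We bound $\bar y$ from below and apply Lemma 1.2. Since $5\le a<b$ and $\gcd(a,b)=1$, we have
$$\Omega\cap[0,3a)\subset\{0,a,b,2a,a+b,2b\},\qquad 2b-a\notin\Omega,\qquad 3b-a\notin\Omega. \tag{13}$$

**Case $|Y|=2$.** Here $a+b=2g$ and $\bar y\ge0$. Hence $T(f)\le ab\le g^2-1$.

**Case $|Y|=3$.** Here $a+b=2g+1$ and $w,w'>0$. If $y>0$, then $\bar y\ge a+1$. If $y=0$, then $w,w'\in\Omega$, and by Lemma 7.4 one of them is at least $2a$. Then $\bar y\ge3a/2\ge a+1$. Hence
$$T(f)\le ab-a-1=a(2g-a)-1\le g^2-1.$$

**Case $|Y|=4$.** Here $a+b=2g+2$ and $w,w'\notin\{0,a,b\}$. We claim that $\bar y\ge2a$. This is clear if both $y+w$ and $y+w'$ are at least $2a$.

Otherwise, say $y+w<2a$. Then $y$ and $y+w$ lie in $\{0,a,b\}$, which forces $y=a$ and $y+w=b$. Since $w'\notin\{0,a,b\}$, the number $y+w'$ exceeds $a$ and is neither $2a$ nor $a+b$. It is also neither $b$ nor $2b$, because $y+w+w'$ would then be $2b-a$ or $3b-a$. By (13), $y+w'\ge3a$. Thus $\bar y\ge(b+3a)/2>2a$, which proves the claim.

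It follows that
$$T(f)\le ab-2a=g^2-(g-a)^2.$$
The coprime integers $a$ and $b$ have even sum, so $a$ is odd. The right side is therefore at most $T_g$. ∎

**Proof of Theorem A.** The upper bound was proved in §6. Let $g$ be large, and let $f$ be a pseudo-Anosov map of $S_g$. If $T(f)<(2g-2)^2/5$, then $T(f)<T_g$. Otherwise, by Proposition 5.1 and the remark following (9), $f$ or $f^{-1}$ is a necklace map with $a\ge5$ and $k\ge2$. Since $\ell(f)=\ell(f^{-1})$, Proposition 7.5 gives $\ell(f)\ge1/T_g$. ∎
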